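\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\x}{\mathbf x}
\newcommand{\y}{\mathbf y}
\newcommand{\cL}{\mathcal L}
\newcommand{\h}{\mathfrak h}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}
\title[G.C.D. at Dirichlet approximations]{Greatest common divisors at Dirichlet approximations to algebraic numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

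\begin{abstract}
We prove analogues of Laurent's theorem and of the G.C.D. inequalities of Bugeaud--Corvaja--Zannier and Levin, with $S$-units replaced by the integer vectors $\x$ that approximate a real algebraic point as well as Dirichlet's theorem guarantees. Suppose that $1,\alpha_1,\dots,\alpha_n$ are linearly independent over $\Q$ and generate a field of degree greater than $n+1$. Then a nonzero polynomial vanishes at only finitely many such $\x$, and two coprime polynomials have G.C.D. at most $\|\x\|^\epsilon$ with finitely many exceptions. Both statements fail in degree $n+1$. More generally, we prove the G.C.D. inequality predicted by Vojta's conjecture for every sequence along which Schmidt's subspace theorem is asymptotically sharp.
\end{abstract}
\maketitle

\section{Introduction and Statements}

Bugeaud, Corvaja and Zannier \cite{BCZ} proved that $\gcd(a^m-1,b^m-1)\le e^{\epsilon m}$ for large $m$, when $a,b\ge2$ are multiplicatively independent integers. Corvaja and Zannier \cite{CZ} extended this to polynomials in two $S$-units, and Levin \cite{Levin} to any number of variables. We recall his result over $\Q$.

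Let $S$ be a finite set of places of $\Q$ containing $\infty$, and let $\Z_S$ be the ring of $S$-integers. For $\x\in\Z_S^N$ put $\|\x\|=\max_{v\in S}\max_i|x_i|_v$. The G.C.D. of finitely many $S$-integers, not all zero, is the positive integer prime to $S$ that generates the same ideal of $\Z_S$. For $S=\{\infty\}$ these are the usual maximum norm and the usual G.C.D.

\begin{theorem}[{\cite[Theorem 4.3]{Levin}}]\label{levin}
Let $f,g\in\Z[x_1,\dots,x_N]$ be coprime and let $\epsilon>0$. There is a finite union $Z$ of translates of proper algebraic subgroups of $\mathbb G_m^N$ such that $\gcd(f(\mathbf u),g(\mathbf u))\le\|\mathbf u\|^\epsilon$ for all $\mathbf u\in(\Z_S^\times)^N\setminus Z$.
\end{theorem}

The shape of $Z$ comes from Laurent's theorem \cite{Laurent}. Later extensions treat almost $S$-units \cite{Xiao}, integral points with respect to numerically proportional divisors \cite{WY,HL}, and, recently, abelian surfaces \cite{AS}. In each case the points lie on, or map to, a semiabelian variety.

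The $S$-units form one of two classical families of points for which the subspace theorem is sharp. The other comes from Dirichlet's theorem. Let $1,\alpha_1,\dots,\alpha_n$ be real algebraic numbers, linearly independent over $\Q$. We call a nonzero $\x=(x_0,\dots,x_n)\in\Z^{n+1}$ a \emph{$\delta$-approximation} of the first or second kind if, respectively,
\[
|x_0+\alpha_1x_1+\dots+\alpha_nx_n|\le\|\x\|^{-n+\delta}
\qquad\text{or}\qquad
\max_{1\le i\le n}|\alpha_ix_0-x_i|\le\|\x\|^{-1/n+\delta}.
\]
There are infinitely many for each $\delta>0$ by Dirichlet's theorem, and finitely many for each $\delta<0$ by Schmidt's \cite{Schmidt}. For $n=1$ they include the continued fraction convergents $p_m/q_m$.

Much less is known about the arithmetic of this family. Ridout's theorem \cite{Ridout} shows that the greatest prime factor of $q_m$ tends to infinity. Bugeaud and Nguyen \cite{BN} proved that infinitely many $q_m$ can belong to a non-degenerate, non-polynomial linear recurrence only in the quadratic case, and they also studied the digits of $q_m$. A G.C.D. inequality is predicted by Vojta's conjecture. To our knowledge it has been open even for $\gcd(p_m-1,q_m-1)$ and the convergents of $\sqrt[3]2$. Our main result proves it in every dimension, with only finitely many exceptions.

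\begin{theorem}\label{main}
Let $1,\alpha_1,\dots,\alpha_n$ be real algebraic numbers, linearly independent over $\Q$, such that $[\Q(\alpha_1,\dots,\alpha_n):\Q]>n+1$. Fix one of the two kinds of approximation. Let $f,g\in\Z[x_0,\dots,x_n]$ be coprime in $\Q[x_0,\dots,x_n]$, with $f$ nonconstant. There is a number $e(f)>0$ with the following property. Given $\epsilon>0$, a finite set of primes $T$, and integers $b\ge2$ and $k\ge1$, there is $\delta>0$ such that all but finitely many $\delta$-approximations $\x$ satisfy:
\begin{enumerate}
\item[(i)] $\|\x\|^{e(f)-\epsilon}\le|f(\x)|\le\|\x\|^{e(f)+\epsilon}$, and in particular $f(\x)\ne0$;
\item[(ii)] $\gcd(f(\x),g(\x))\le\|\x\|^\epsilon$;
\item[(iii)] the largest divisor of $f(\x)$ composed of primes in $T$ is at most $\|\x\|^\epsilon$;
\item[(iv)] $|f(\x)|$ has more than $k$ nonzero digits in base $b$.
\end{enumerate}
\end{theorem}

The hypothesis on the degree is necessary. In degree $n+1$, parts (i) and (ii) fail for every choice of the $\alpha_i$ (Remark \ref{sharp}). For the golden ratio, for instance, the Fibonacci number $F_{2m}$ divides both $F_{4m+1}-1$ and $F_{4m+2}-1$.

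\begin{cor}\label{conv}
Let $p_m/q_m$ be the convergents of a real algebraic number of degree at least $3$, and let $f,g\in\Z[X,Y]$ be nonzero.
\begin{enumerate}
\item[(i)] If $f$ and $g$ are coprime and $\epsilon>0$, then $\gcd(f(p_m,q_m),g(p_m,q_m))\le q_m^\epsilon$ for all large $m$.
\item[(ii)] If $f(p_m,q_m)$ divides $g(p_m,q_m)$ for infinitely many $m$, then $f$ divides $g$ in $\Q[X,Y]$.
\end{enumerate}
In particular, the multiplicative order of $p_m$ modulo $q_m$ tends to infinity.
\end{cor}

If $[0;a_1,\dots,a_m]$ is a palindrome, then $q_m$ divides $p_m^2\pm1$. So part (ii) contains the theorem of Adamczewski and Bugeaud \cite{AB} that a continued fraction beginning with arbitrarily long palindromes is quadratic or transcendental. We can also treat several numbers at once, with no condition on the relative sizes of the convergents.

\begin{theorem}\label{several}
Let $\alpha_1,\dots,\alpha_k$ be real algebraic numbers of degree at least $3$, no two of which are related by a M\"obius transformation with rational coefficients. Let $f,g$ be nonzero coprime integer polynomials in $2k$ variables, and let $\epsilon>0$. Let $\x=(q_1,p_1,\dots,q_k,p_k)$, where $p_i/q_i$ is any convergent of $\alpha_i$. If $\min_iq_i$ is large enough, then
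\[
f(\x)\ne0\qquad\text{and}\qquad\gcd(f(\x),g(\x))\le(\max_iq_i)^\epsilon.
\]
\end{theorem}

The G.C.D. inequality itself holds for arbitrary linear forms at arbitrary places. A sequence in $\Q^N$ is \emph{generic} in an irreducible closed subvariety $V\subset\A^N_\Q$ if it lies in $V$, and each polynomial that is nonzero on $V$ vanishes at only finitely many terms. Every sequence has a subsequence that is generic in some $V$.

\begin{theorem}\label{extremal}
For $v\in S$, let $L_{v,1},\dots,L_{v,N}$ be linearly independent linear forms with algebraic coefficients. Let $(\x_j)$ be a sequence in $\Z_S^N$ with $\|\x_j\|\to\infty$, having only finitely many terms in each proper subspace of $\Q^N$, such that
\[
\prod_{v\in S}\prod_{i=1}^N|L_{v,i}(\x_j)|_v\le\|\x_j\|^{o(1)}.
\]
Suppose that $(\x_j)$ is generic in $V$, and that the common zeros of $f_1,\dots,f_s\in\Z[x_1,\dots,x_N]$ have codimension at least $2$ in $V$. Then
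\[
\gcd(f_1(\x_j),\dots,f_s(\x_j))\le\|\x_j\|^{o(1)}.
\]
\end{theorem}

Taking $L_{v,i}=x_i$ and $V=\A^N$ gives the inequality of Theorem \ref{levin} along generic sequences of $S$-units.

To explain the source of the prediction, we recall Vojta's conjecture \cite{Vojta}. Its relation to G.C.D. problems was pointed out by Silverman \cite{Silverman}.

\begin{conjecture}
Let $X$ be a smooth projective variety over a number field, $D$ a simple normal crossings divisor, $A$ an ample divisor, $S$ a finite set of places, and $\epsilon>0$. Then $m_{D,S}+h_{K_X}\le\epsilon h_A+O(1)$ at the rational points outside a proper closed subset.
\end{conjecture}

Let $X$ be the blowup of $\mathbb P^2$ at the affine points $(0,0)$ and $(1,1)$. Let $D$ consist of the line at infinity and the strict transforms of the lines $x=\alpha'y$, where $\alpha'$ runs over the conjugates of $\alpha$. At the point $(p,q)$ given by a convergent of $\alpha$, with $S$ the archimedean places,
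\[
m_{D,S}\ge3\log q-O(1),\qquad h_{K_X}=-3\log q+\log\gcd(p-1,q-1)+O(1).
\]
So the conjecture predicts $\gcd(p-1,q-1)\ll q^\epsilon$ outside a curve. We confirm the prediction only for points at which the subspace theorem is sharp, as it is here. We do not prove Vojta's inequality for the other points of $X$, and our results are ineffective.

The proof has two parts. The first shows that passing to the ideal of a subscheme of codimension $2$ costs only a lower order term in the subspace theorem. This comparison is due to Corvaja--Zannier and Levin for tori, and Wang and Yasufuku \cite{WY} carried it out on blowups. We combine it with the semistability theory of Faltings and W\"ustholz \cite{FW}.

The second part replaces Laurent's theorem. To each Galois conjugate of the linear forms we attach a self-adjoint operator, and we show that the variety $V$ is invariant under the Lie algebra these operators generate. For $S$-units this algebra is commutative. For the convergents of a number of degree at least $3$ it is $\mathfrak{sl}_2$, which leaves no room for an exceptional curve. The Hermitian metrics involved were used by Faltings \cite{Faltings} and Totaro \cite{Totaro} to prove that tensor products are semistable. What we need is the case of equality in their argument.

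Section \ref{background} contains the background. In Section \ref{deduce} we state the two parts as Theorems \ref{gcdthm} and \ref{invthm} and deduce the results above. The two theorems are proved in Sections \ref{invsec} and \ref{gcdsec}.

\section{Notation and Background Material}\label{background}

\subsection{Systems and weights}
We regard $\Qb$ as a subfield of $\C$ and fix an extension of each $|\cdot|_v$ to $\Qb$, the usual one for $v=\infty$. Let $R=\Q[x_1,\dots,x_N]$, let $R_d$ be the space of polynomials of degree at most $d$, and let $E$ be the space of linear forms. A subscript $\C$ denotes extension of scalars. We use that a subspace of $\C^N$ stable under $\Aut(\C)$ is defined over $\Q$.

A \emph{system} $\cL$ consists of a basis $L_{v,1},\dots,L_{v,N}$ of $E\otimes\Qb$ for each $v\in S$, together with real numbers $c_{v,i}$ such that $\sum_{v,i}c_{v,i}=0$. A sequence $(\x_j)$ in $\Z_S^N$ \emph{satisfies} $\cL$, with respect to real numbers $Q_j\to\infty$, if
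\[
|L_{v,i}(\x_j)|_v\le Q_j^{c_{v,i}+o(1)}\qquad\text{for all }v\in S\text{ and all }i.
\]
Give the monomial $\prod_iL_{v,i}^{m_i}$ the weight $\sum_im_ic_{v,i}$. For a nonzero $f\in R\otimes\Qb$, let $w_v(f)$ be the largest weight of such a monomial occurring in $f$. If $(\x_j)$ satisfies $\cL$, then
\begin{equation}\label{upper}
|f(\x_j)|_v\le Q_j^{w_v(f)+o(1)}.
\end{equation}

The \emph{weight} of a finite dimensional space with an increasing filtration $(F_t)_{t\in\mathbb R}$ is $\sum_tt\dim(F_t/F_{<t})$. Subspaces and quotients carry the induced filtrations, and the weight of a space is the weight of a subspace plus that of the quotient. The function $w_v$ filters $R_d\otimes\Qb$. For a subquotient $W$ of $R_d$ over $\Q$, let $w(W)$ be the sum over $v\in S$ of the weights of $W\otimes\Qb$. With $C=\sum_v\max_i|c_{v,i}|$ we have
\begin{equation}\label{weights}
w(R_d)=0\qquad\text{and}\qquad|w(W)|\le Cd\dim W.
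\end{equation}
The first formula holds because each variable has the same total exponent in the monomials of degree at most $d$.

Let $\Sigma$ be the Galois group of a finite Galois extension of $\Q$ containing the coefficients of the $L_{v,i}$. For $v\in S$ and $\sigma\in\Sigma$, the forms $\sigma L_{v,i}$ with the weights $c_{v,i}$ define in the same way a filtration of $(R_d)_\C$. We call it the \emph{$(v,\sigma)$-filtration}. For a complex subspace $U$, let $w_{v,\sigma}(U)$ be its weight for this filtration, and put
\[
w(U)=\frac1{|\Sigma|}\sum_{v,\sigma}w_{v,\sigma}(U).
\]
If $W\subset R_d$ is a subspace over $\Q$, then $w_{v,\sigma}(W_\C)$ does not depend on $\sigma$, so $w(W_\C)=w(W)$.

\begin{defi}
The system $\cL$ is \emph{semistable} if $w(W)\ge0$ for every subspace $W\subset E$ over $\Q$.

Given a Hermitian inner product on $E_\C$, let $H_{v,\sigma}$ be the self-adjoint operator equal to $t$ on the orthogonal complement of $F_{<t}$ in $F_t$, where $(F_t)$ is the $(v,\sigma)$-filtration of $E_\C$. We call $\cL$ \emph{balanced}, for this inner product, if $\sum_{v,\sigma}H_{v,\sigma}=0$. We then write $\h$ for the complex Lie algebra generated by the $H_{v,\sigma}$. It acts on $R_\C$ by derivations.
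\end{defi}

A balanced system stays balanced if all its weights are multiplied by the same $t\ge0$, or if a place is added with $L_{v,i}=x_i$ and $c_{v,i}=0$. The direct sum of balanced systems in disjoint sets of variables is balanced for the orthogonal sum of the inner products.

Finally, a generic subsequence of a given sequence is obtained as follows. Take $V$ minimal among the closed sets over $\Q$ that contain infinitely many terms, and keep the terms lying in $V$.

\subsection{Basic propositions}
We use the following form of the subspace theorem, due to Schmidt and Schlickewei. Here $H$ is the multiplicative projective height.

\begin{theorem}[{\cite[Corollary 7.2.5]{BG}}]\label{subspace}
Let $M\ge2$ and $\epsilon>0$. For $v\in S$, let $\ell_{v,1},\dots,\ell_{v,M}$ be linearly independent linear forms in $M$ variables with algebraic coefficients. The nonzero $\y\in\Z_S^M$ with $\prod_{v,i}|\ell_{v,i}(\y)|_v<H(\y)^{-\epsilon}$ lie in finitely many proper subspaces of $\Q^M$.
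\end{theorem}

\begin{proposition}\label{basic}
Let $M\ge1$, and let $\ell_{v,i}$ be as above. Let $(\y_j)$ be a sequence in $\Z_S^M$ with only finitely many terms in each proper subspace of $\Q^M$. If $Q_j\to\infty$ and $|\ell_{v,i}(\y_j)|_v\le Q_j^{b_{v,i}+o(1)}$ for all $v$ and $i$, then $\sum_{v,i}b_{v,i}\ge0$.
\end{proposition}

\begin{proof}
For $M=1$ this follows from the product formula. Let $M\ge2$. The hypothesis gives $H(\y_j)\le Q_j^{C'}$ for some $C'>0$ and all large $j$. If the sum were negative, the $\y_j$ with $j$ large would satisfy the inequality of Theorem \ref{subspace} for some $\epsilon>0$. Infinitely many would then lie in one proper subspace.
\end{proof}

For a variety $V\subset\A^N_\Q$ with ideal $I\subset R$, put $I_d=I\cap R_d$ and $B_d=R_d/I_d$.

\begin{proposition}\label{slope}
Let $(\x_j)$ satisfy $\cL$ and be generic in $V$. Let $W\subset B_d$ be a subspace with basis $G_1,\dots,G_M$, where $M\ge1$. Let $D_j=Q_j^{\gamma+o(1)}$ be positive integers prime to $S$ such that $G_i(\x_j)\in D_j\Z_S$ for all $i$ and $j$. Then $\gamma\dim W\le w(W)$. In particular, $w(B_d)\ge0$.
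\end{proposition}

\begin{proof}
Put $\y_j=D_j^{-1}(G_1(\x_j),\dots,G_M(\x_j))\in\Z_S^M$. By genericity, only finitely many $\y_j$ lie in any proper subspace.

For each $v$, choose a basis of $W\otimes\Qb$ adapted to the filtration at $v$, and express its elements as linear forms $\ell_{v,i}$ in $G_1,\dots,G_M$. An element of level $t$ is represented by a polynomial $f$ with $w_v(f)\le t$. By \eqref{upper}, the corresponding form satisfies $|\ell_{v,i}(\y_j)|_v\le Q_j^{t+o(1)}|D_j|_v^{-1}$. Now $|D_j|_\infty=D_j$, and $|D_j|_v=1$ for the finite $v\in S$. So Proposition \ref{basic} gives $w(W)-\gamma M\ge0$.

For the last assertion take $W=B_d$, $D_j=1$, and a basis represented by polynomials with integer coefficients.
\end{proof}

\begin{proposition}\label{growth}
Let $(\x_j)$ satisfy $\cL$ and be generic in $\A^N$. Then $|f(\x_j)|_v=Q_j^{w_v(f)+o(1)}$ for every nonzero $f\in R$ and every $v\in S$.
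\end{proposition}

\begin{proof}
The upper bound is \eqref{upper}. Suppose that $|f(\x_j)|_v\le Q_j^{w_v(f)-\eta}$ along a subsequence, with $\eta>0$. Let $d=\deg f$, and let $\y_j$ be the vector of values at $\x_j$ of all monomials of degree at most $d$.

At each place $u\in S$, use the monomials in the $L_{u,i}$ as a basis of $R_d\otimes\Qb$. At $v$, choose one monomial of weight $w_v(f)$ occurring in $f$, and replace it by $f$. This is still a basis. The resulting exponents add up to $w(R_d)-\eta<0$, contrary to Proposition \ref{basic}.
\end{proof}

\section{Proof of Theorems \ref{main}, \ref{several} and \ref{extremal}}\label{deduce}

We derive these results from two theorems and a proposition.

\begin{theorem}\label{gcdthm}
Let $\cL$ be semistable, and let $(\x_j)$ satisfy $\cL$ and be generic in $V$. If the common zeros of $f_1,\dots,f_s\in\Z[x_1,\dots,x_N]$ have codimension at least $2$ in $V$, then
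\[
\gcd(f_1(\x_j),\dots,f_s(\x_j))\le Q_j^{o(1)}.
\]
\end{theorem}

\begin{theorem}\label{invthm}
Let $\cL$ be balanced.
\begin{enumerate}
\item[(i)] Every subspace $W\subset R_d$ satisfies $w(W)\ge0$, and if $w(W)=0$ then $W_\C$ is stable under $\h$. In particular, $\cL$ is semistable.
\item[(ii)] If $(\x_j)$ satisfies $\cL$ and is generic in $V$, then the ideal of $V$ in $R_\C$ is stable under $\h$.
\end{enumerate}
\end{theorem}

The two kinds of approximation correspond to two systems with $S=\{\infty\}$ and $N=n+1$:
\begin{itemize}
\item $\cL_1$ has the form $x_0+\sum_i\alpha_ix_i$ with weight $-n$, and $x_1,\dots,x_n$ with weight $1$;
\item $\cL_2$ has the form $x_0$ with weight $1$, and the $n$ forms $\alpha_ix_0-x_i$ with weight $-1/n$.
\end{itemize}

\begin{proposition}\label{lie}
Under the hypotheses on the $\alpha_i$ in Theorem \ref{main}, each of $\cL_1$ and $\cL_2$ is balanced for an inner product with the following property. There is a decomposition $E_\C=E_1\oplus\dots\oplus E_r$ into subspaces of dimension at least $2$, permuted transitively by $\Aut(\C)$, such that
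\[
[\h,\h]=\mathfrak{sl}(E_1)\oplus\dots\oplus\mathfrak{sl}(E_r).
\]
\end{proposition}

Put $G=\prod_i\mathrm{SL}(E_i)$. It acts on $\C^N=E_\C^*$. This group is generated by exponentials, so a subspace of $(R_d)_\C$ stable under $\h$ is stable under $G$.

A nonzero rational point $\x$, viewed as a functional on $E_\C$, is nonzero on some $E_i$. By transitivity it is nonzero on all of them. Since $\mathrm{SL}(E_i)$ is transitive on $E_i^*\setminus\{0\}$, we obtain:
\begin{equation}\label{orbit}
\text{the $G$-orbit of every nonzero point of $\Q^N$ is Zariski dense in $\C^N$.}
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\cL$ be $\cL_1$ or $\cL_2$, according to the kind, and put $e(f)=w_\infty(f)=w(\Q f)$. By Theorem \ref{invthm}(i), $e(f)\ge0$. If $e(f)=0$, then $G$ preserves the line $\C f$. As $G$ has no nontrivial character, $f$ is then $G$-invariant, hence constant by \eqref{orbit}. So $e(f)>0$.

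Suppose that no $\delta$ works. Then for each $j$ there is a $(1/j)$-approximation $\x_j$ with $\|\x_j\|\ge j$ that violates one of (i)--(iv). Passing to a subsequence, we may assume that it is always the same statement, and that $(\x_j)$ is generic in some $V$. The sequence satisfies $\cL$ with $Q_j=\|\x_j\|$. By Theorem \ref{invthm}(ii), $V(\C)$ is stable under $G$, so $V=\A^N$ by \eqref{orbit}.

Proposition \ref{growth} now shows that (i) holds for large $j$, and Theorem \ref{gcdthm} shows the same for (ii). For (iii), add the primes $p\in T$ to $S$, with $L_{p,i}=x_i$ and weights $0$. Then $w_p(f)=0$, and Proposition \ref{growth} gives $|f(\x_j)|_p=Q_j^{o(1)}$.

So it must be (iv) that fails. After passing to a subsequence, we have
\[
\pm f(\x_j)=d_1u_{j,1}+\dots+d_{k'}u_{j,k'}.
\]
Here the sign, $k'\le k$ and the nonzero digits $d_l$ are fixed, and the $u_{j,l}$ are powers of $b$ with $1\le u_{j,l}\le|f(\x_j)|$. Let $S$ consist of $\infty$ and the primes dividing $b$. We may assume that $\log|u_{j,l}|_v/\log Q_j$ converges to some $c'_{v,l}$ for each $v\in S$ and each $l$. The product formula gives $\sum_vc'_{v,l}=0$, so these numbers define a balanced system in one variable $u_l$.

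The points $(\x_j,\mathbf u_j)$ satisfy the direct sum of $\cL$ and these $k'$ systems. The operators of the direct sum act by scalars on each $u_l$. Hence the derived algebra of the Lie algebra they generate is $[\h,\h]$, acting on the $x$-variables alone. Pass to a subsequence generic in some $V'$. By Theorem \ref{invthm}(ii) and \eqref{orbit}, $V'$ contains $\A^N\times\{\mathbf u_j\}$. But $\pm f-\sum_ld_lu_l$ vanishes on $V'$, so $f$ is constant, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{conv}]
For each $\delta>0$, the vector $(q_m,p_m)$ is a $\delta$-approximation of the second kind once $m$ is large, and its norm is comparable to $q_m$. This gives (i).

For (ii), write $f=hf_1$ and $g=hg_1$ in $\Z[X,Y]$ with $f_1,g_1$ coprime, and suppose that $f_1$ is nonconstant. For large $m$ we have $h(p_m,q_m)\ne0$ by Theorem \ref{main}(i). So $f_1(p_m,q_m)$ divides $g_1(p_m,q_m)$ infinitely often. This contradicts parts (i) and (ii) of Theorem \ref{main} with $\epsilon<e(f_1)/2$.

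The last assertion is the case $f=Y$ and $g=X^l-1$, for $l\ge1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{several}]
Consider a sequence $(\x_j)$ of such vectors with $\min_iq_i\to\infty$, generic in some $V$. Let $Q_j=\max_iq_i$. We may assume that $\log q_i/\log Q_j\to t_i$ for each $i$. The sequence satisfies the direct sum of the systems $\cL_2$ of the $\alpha_i$, with the weights of the $i$-th multiplied by $t_i$. This sum is balanced. By Theorem \ref{gcdthm}, it suffices to show that $V=\A^{2k}$. We argue by induction on $k$, the case $k=0$ being trivial.

Let $J=\{i:t_i>0\}$, which is not empty. The algebra $\h$ is generated by the elements $(t_iH^{(i)}_\sigma)_{i\in J}$. Here $H_\sigma^{(i)}$ has eigenvalues $\pm1$, and its $(-1)$-eigenline is spanned by $\sigma(\alpha_i)x_0-x_1$. So $\h\subset\bigoplus_{i\in J}\mathfrak{sl}_2$, and by Proposition \ref{lie} it projects onto each summand.

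Suppose that $\h$ does not project onto the sum of two summands $i\ne l$. By Goursat's lemma, its image there is the graph of an automorphism of $\mathfrak{sl}_2$. Such an automorphism is conjugation by a matrix, which must match the eigenlines of the negative eigenvalues. Hence there is a M\"obius transformation $\mu$ with $\mu(\sigma\alpha_i)=\sigma\alpha_l$ for all $\sigma$. Every conjugate of $\mu$ under $\Aut(\C)$ has the same property. It therefore equals $\mu$, because $\alpha_i$ has at least three conjugates. So $\mu$ is rational, contrary to the hypothesis.

Thus, for $i\ne l$, the kernel in $\h$ of the $l$-th projection maps onto the $i$-th summand. Since $\mathfrak{sl}_2$ is perfect, the iterated bracket of these kernels over all $l\ne i$ also maps onto it. This bracket lies in all of the kernels, so $\h$ contains the $i$-th summand. Hence $\h=\bigoplus_{i\in J}\mathfrak{sl}_2$.

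By Theorem \ref{invthm}(ii), $V$ contains $\A^{2|J|}\times\{\x_j'\}$ for every $j$, where $\x_j'$ consists of the pairs with index outside $J$. By induction the $\x'_j$ are Zariski dense in $\A^{2k-2|J|}$. So $V=\A^{2k}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{extremal}]
It suffices to prove the bound along some subsequence of any given subsequence. Put $Q_j=\|\x_j\|$. The rational zeros of $L_{v,i}$ form a proper subspace, so $L_{v,i}(\x_j)\ne0$ for large $j$. By Liouville's inequality, $\log|L_{v,i}(\x_j)|_v/\log Q_j$ is then bounded. We may assume that it converges to some $c_{v,i}$.

The hypothesis gives $\sum c_{v,i}\le0$, and Proposition \ref{basic} gives $\sum c_{v,i}\ge0$. We thus obtain a system $\cL$ that is satisfied by $(\x_j)$.

Let $W\subset E$ be a nonzero subspace. Apply Proposition \ref{basic} to the values at $\x_j$ of a basis of $W$ with integer coefficients, using at each place a basis of $W\otimes\Qb$ adapted to the filtration. This gives $w(W)\ge0$. So $\cL$ is semistable, and Theorem \ref{gcdthm} applies.
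\end{proof}

\begin{remark}\label{sharp}
Suppose that $F=\Q(\alpha_1,\dots,\alpha_n)$ has degree $n+1$, and put $\alpha_0=1$. Choose an integer $c\ge1$ such that the $c\alpha_i$ are integral and $c\mathcal O_F\subset\sum_i\Z\alpha_i$. By the unit theorem there are units $\eta\to0$ whose other conjugates have absolute value comparable to $|\eta|^{-1/n}$.

Writing $c\eta=\sum_i\alpha_ix_i$ gives approximations of the first kind. Putting $x_i=\mathrm{Tr}_{F/\Q}(c\alpha_i/\eta)$ gives approximations of the second kind, as in \cite{Peck}; see also \cite{BdM}. In either case we get infinitely many $\delta$-approximations for every $\delta>0$. Each is the coordinate vector, in a fixed basis of $F$, of an element of norm $\pm c^{n+1}$.

They are therefore zeros of an integer polynomial $f$ with $f(0)\ne0$. This $f$ is coprime to each $x_i$, and $\gcd(f(\x),x_i)=\|\x\|$ for some $i$. So parts (i) and (ii) of Theorem \ref{main} fail.
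\end{remark}

\begin{remark}
The variety $V$ need not be an affine space. Let $\alpha$ have degree at least $3$, and consider the vectors $(q_m,p_m,q_{m+1},p_{m+1})$ with $m$ of fixed parity. Roth's theorem gives $q_{m+1}=q_m^{1+o(1)}$, so these vectors satisfy the sum of two copies of $\cL_2$. Here $\h=\mathfrak{sl}_2$ acts diagonally. By Theorem \ref{invthm}, the sequence is generic in one of the quadrics $\det=\pm1$. Theorem \ref{gcdthm} then gives, for any nonzero integral binary form $\Phi$,
\[
\gcd\bigl(\Phi(p_m,q_m),\Phi(p_{m+1},q_{m+1})\bigr)\le q_m^{o(1)}.
\]
\end{remark}

\section{Proof of Theorem \ref{invthm} and Proposition \ref{lie}}\label{invsec}

\subsection{Proof of Theorem \ref{invthm}}
We begin with a lemma from linear algebra.

\begin{lemma}\label{trace}
Let $H$ be a self-adjoint operator on a finite dimensional Hermitian space. Filter the space by the sums of the eigenspaces with eigenvalue at most $t$. Let $U$ be a subspace, with orthogonal projection $P_U$. Then the weight of $U$ is at least $\tr(P_UH)$. If equality holds, then $HU\subset U$.
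\end{lemma}

\begin{proof}
Let $t_1<\dots<t_r$ be the eigenvalues, and let $P_i$ be the orthogonal projection onto $F_{t_i}$. Then $H=t_r-\sum_{i<r}(t_{i+1}-t_i)P_i$. The weight of $U$ is
\begin{equation}\label{abel}
t_r\dim U-\sum_{i<r}(t_{i+1}-t_i)\dim(U\cap F_{t_i}).
\end{equation}
Extend an orthonormal basis of $U\cap F_{t_i}$ to an orthonormal basis $(e_l)$ of $U$. Then
\[
\tr(P_UP_i)=\sum_l\|P_ie_l\|^2\ge\dim(U\cap F_{t_i}).
\]
Equality holds only if the added vectors are orthogonal to $F_{t_i}$, and in that case $P_iU\subset U$. Both assertions follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{invthm}]
Identify $(R_d)_\C$ with the orthogonal sum of the spaces of symmetric tensors in $E_\C^{\otimes l}$, for $0\le l\le d$. The derivations $H_{v,\sigma}$ are then self-adjoint on $(R_d)_\C$, and their sum is $0$.

An eigenbasis of $H_{v,\sigma}$ on $E_\C$ and the basis $(\sigma L_{v,i})$ are adapted to the same filtration. So their monomials of weight at most $t$ span the same space. Thus the filtration of $(R_d)_\C$ defined by $H_{v,\sigma}$ is the $(v,\sigma)$-filtration. Lemma \ref{trace} gives
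\[
|\Sigma|\,w(W)=\sum_{v,\sigma}w_{v,\sigma}(W_\C)\ge\tr\Bigl(P_{W_\C}\sum_{v,\sigma}H_{v,\sigma}\Bigr)=0.
\]
If $w(W)=0$, then equality holds in the lemma for every $(v,\sigma)$, so $W_\C$ is stable under every $H_{v,\sigma}$. This proves (i).

For (ii), we have $w(I_d)+w(B_d)=w(R_d)=0$. The first term is nonnegative by (i), and the second by Proposition \ref{slope}. Hence $w(I_d)=0$, and $(I_d)_\C$ is stable under $\h$ for every $d$.
\end{proof}

\subsection{Proof of Proposition \ref{lie}}
For $\sigma\in\Sigma$ put $a_\sigma=(1,\sigma\alpha_1,\dots,\sigma\alpha_n)\in\C^N$. The group $\Aut(\C)$ permutes these vectors transitively. By linear independence, none of them lies in a proper subspace defined over $\Q$. In particular they span $\C^N$. We put them in radial isotropic position, in the sense of Barthe \cite{Barthe} and Forster \cite{Forster}. We include the argument, since we also need the decomposition that it produces.

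\begin{lemma}\label{isotropic}
There are a Hermitian inner product on $\C^N$ and an orthogonal decomposition $\C^N=U_1\oplus\dots\oplus U_r$ with the following properties. Write $\Pi_\sigma$ for the orthogonal projection onto $\C a_\sigma$.
\begin{enumerate}
\item[(a)] The $U_i$ have the same dimension $m\ge2$, and $\Aut(\C)$ permutes them transitively.
\item[(b)] $\sum_\sigma\Pi_\sigma$ is the scalar $|\Sigma|/N$.
\item[(c)] The $\Pi_\sigma$ generate the Lie algebra $\bigoplus_i\mathfrak{gl}(U_i)$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{The decomposition.} For a subspace $U\subset\C^N$ put
\[
\phi(U)=\frac{\#\{\sigma:a_\sigma\in U\}}{|\Sigma|}-\frac{\dim U}N.
\]
We have $\phi(U+U')+\phi(U\cap U')\ge\phi(U)+\phi(U')$. So the subspaces that maximize $\phi$ are closed under sums and intersections. The largest of them is stable under $\Aut(\C)$, hence defined over $\Q$. It is therefore $\C^N$ or contains no $a_\sigma$. It follows that $\max\phi=0$.

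Let $U_1,\dots,U_r$ be the minimal nonzero subspaces with $\phi=0$. Each contains some $a_\sigma$, and any two meet in $0$, so they are finite in number. They are permuted by $\Aut(\C)$. Hence every $a_\sigma$ lies in exactly one of them, and they are permuted transitively.

Summing $\phi(U_i)=0$ over $i$ gives $\sum_i\dim U_i=N$. As the $a_\sigma$ span $\C^N$, the sum of the $U_i$ is direct. If their common dimension $m$ were $1$, there would be only $N$ distinct vectors $a_\sigma$, because each has first coordinate $1$. This would mean $[\Q(\alpha_1,\dots,\alpha_n):\Q]=n+1$. So $m\ge2$.

Fix $U=U_i$. For $U'\subset U$, let $\theta(U')$ be the proportion of the $\sigma$ with $a_\sigma\in U$ for which $a_\sigma\in U'$. Minimality of $U$ gives
\begin{equation}\label{stable}
\theta(U')<\frac{\dim U'}m\qquad\text{whenever }0\ne U'\subsetneq U.
\end{equation}

\emph{The inner product.} Start from any inner product on $U$. For $g\in\mathrm{SL}(U)$, let $\Psi(g)$ be the average of $\log\|ga_\sigma\|$ over the $\sigma$ with $a_\sigma\in U$. We claim that $\Psi$ attains a minimum.

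Let $g_j\to\infty$ in $\mathrm{SL}(U)$. Let $\lambda_{j,1}\le\dots\le\lambda_{j,m}$ be the singular values of $g_j$, with orthonormal eigenvectors $e_{j,l}$ of $g_j^*g_j$. Along a subsequence, $e_{j,l}\to e_l$. Let $U^l$ be the span of $e_1,\dots,e_l$. If $a_\sigma\notin U^{l-1}$, then $\|g_ja_\sigma\|\gg\lambda_{j,l}$. Using $\prod_l\lambda_{j,l}=1$ and partial summation, we obtain
\begin{align*}
\Psi(g_j)&\ge\sum_{l=1}^m\bigl(\theta(U^l)-\theta(U^{l-1})\bigr)\log\lambda_{j,l}-O(1)\\
&=\sum_{l=1}^{m-1}\Bigl(\frac lm-\theta(U^l)\Bigr)\log\frac{\lambda_{j,l+1}}{\lambda_{j,l}}-O(1).
\end{align*}
This tends to infinity by \eqref{stable}, since $\lambda_{j,m}/\lambda_{j,1}\to\infty$. The claim follows.

Change the inner product so that the minimum occurs at the identity. Differentiating $\Psi(\exp sA)$ at $s=0$ shows that $\sum_{a_\sigma\in U}\tr(A\Pi_\sigma)=0$ for every self-adjoint $A$ of trace zero on $U$. So $\sum_{a_\sigma\in U}\Pi_\sigma$ is a scalar on $U$. Its trace is $m|\Sigma|/N$, so the scalar is $|\Sigma|/N$. Declaring the $U_i$ orthogonal gives (a) and (b).

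\emph{The Lie algebra.} Let $\mathfrak g$ be generated by the $\Pi_\sigma$. Clearly $\mathfrak g\subset\bigoplus_i\mathfrak{gl}(U_i)$. For a subspace $U'$, regard $\mathfrak{gl}(U')$ as acting by zero on the orthogonal complement of $U'$. Then $\mathfrak g$ contains $\mathfrak{gl}(\C a_\sigma)$ for every $\sigma$.

Suppose that $\mathfrak{gl}(U')\subset\mathfrak g$ with $0\ne U'\subsetneq U=U_i$. By \eqref{stable}, some $a_\sigma\in U$ lies neither in $U'$ nor in its orthogonal complement in $U$. Write $a_\sigma=s_1e_1+s_0e_0$, with $s_0,s_1>0$ and unit vectors $e_1\in U'$ and $e_0\perp U'$. Extend $e_1$ to an orthonormal basis $e_1,e_2,\dots$ of $U'$, and let $e_{kl}$ be the matrix units. Then
\[
\Pi_\sigma=\lambda e_{11}+\mu(e_{10}+e_{01})+\nu e_{00}\qquad\text{with }\mu,\nu>0.
\]
Bracketing once and twice with $e_{11}$ gives $\mu(e_{10}-e_{01})$ and $\mu(e_{10}+e_{01})$. Hence $e_{10}$, $e_{01}$ and $e_{00}$ lie in $\mathfrak g$. For $k\ge2$, so do $e_{k0}=[e_{k1},e_{10}]$ and $e_{0k}=[e_{01},e_{1k}]$. Thus $\mathfrak{gl}(U'\oplus\C e_0)\subset\mathfrak g$, and (c) follows by induction.
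\end{proof}

\begin{proof}[Proof of Proposition \ref{lie}]
For $\cL_1$, identify $E_\C$ with $\C^N$ by taking coefficients, and put $E_i=U_i$. The step of weight $-n$ in the $(\infty,\sigma)$-filtration is $\C a_\sigma$. So $H_{\infty,\sigma}=1-N\Pi_\sigma$.

For $\cL_2$, regard $E_\C$ as the dual of $\C^N$, with the dual inner product, and put $E_i=U_i^*$. The step of weight $-1/n$ consists of the forms vanishing at $a_\sigma$. This is the kernel of the transpose $\Pi_\sigma^t$, which is again an orthogonal projection of rank one. So $H_{\infty,\sigma}=(N\Pi^t_\sigma-1)/n$.

In both cases the operators add up to $0$, by Lemma \ref{isotropic}(b). By part (c), $\h+\C=\bigoplus_i\mathfrak{gl}(E_i)$, where $\C$ stands for the scalars. Taking derived algebras completes the proof.
\end{proof}

\section{Proof of Theorem \ref{gcdthm}}\label{gcdsec}

We recall the tensor product theorem of Faltings and W\"ustholz, in our sign convention.

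\begin{theorem}[{\cite[Theorem 4.1]{FW}}; see also \cite{Totaro}]\label{tensor}
Consider two finite dimensional complex vector spaces, each with a family of real filtrations indexed by the same finite set. Suppose that, for each of the two spaces, the total weight is $0$ on the whole space and nonnegative on every subspace. Then the same is true of their tensor product, with the product filtrations.
\end{theorem}

It is enough to know this for rational weights. For fixed flags, the hypothesis is a finite set of linear conditions on the weights with integer coefficients, and the conclusion is preserved under limits.

\begin{cor}\label{positive}
If $\cL$ is semistable, then $w(W)\ge0$ for every $d$ and every subspace $W\subset R_d$.
\end{cor}

For balanced systems this is Theorem \ref{invthm}(i). So Theorem \ref{tensor} is needed only for Theorem \ref{extremal}.

\begin{proof}
Formula \eqref{abel} shows that $w$ takes finitely many values on the subspaces of $E_\C$, and that
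\[
w(U+U')+w(U\cap U')\le w(U)+w(U').
\]
Hence there is a largest subspace that minimizes $w$. The group $\Aut(\C)$ permutes the $(v,\sigma)$-filtrations, so this subspace is defined over $\Q$. Therefore $w\ge0$ on all subspaces of $E_\C$.

By Theorem \ref{tensor}, $w\ge0$ on all subspaces of $E_\C^{\otimes l}$. The same then holds for the forms of degree $l$, which with their filtrations are the symmetric tensors.

Finally, the property passes to direct sums. Let $U\subset A\oplus A'$, and let $U'$ be its image in $A'$. The projection preserves the filtrations, so $w(U)\ge w(U\cap A)+w(U')$, where $U'$ is filtered as a subspace of $A'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gcdthm}]
Let $I$ be the ideal of $V$, and let $J=I+(f_1,\dots,f_s)\subset R$. Some $f_i$ is nonzero on $V$. After discarding finitely many terms, the integers
\[
D_j=\gcd(f_1(\x_j),\dots,f_s(\x_j))
\]
are therefore defined, and they are bounded by a fixed power of $Q_j$. If $J=R$, they divide a fixed integer and we are done. So assume $J\ne R$. Then $\nu=\dim V\ge2$. Passing to a subsequence, we may assume that $D_j=Q_j^{\gamma+o(1)}$, and we must show that $\gamma=0$.

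Let $W_d\subset B_d$ be the image of $J\cap R_d$. Then $B_d/W_d=R_d/(J\cap R_d)$, and $J$ defines a subscheme of dimension at most $\nu-2$. The theory of Hilbert polynomials gives, as $d\to\infty$,
\begin{equation}\label{hilbert}
\dim(B_d/W_d)\ll d^{\nu-2},\qquad\dim W_d\gg d^\nu.
\end{equation}

By Corollary \ref{positive} and \eqref{weights}, we have $w(B_d)=-w(I_d)\le0$. Hence
\begin{equation}\label{loss}
w(W_d)=w(B_d)-w(B_d/W_d)\le Cd\dim(B_d/W_d)\ll d^{\nu-1}.
\end{equation}

After clearing denominators, $W_d$ has a basis whose elements are congruent modulo $I$ to sums $\sum_ig_if_i$ with $g_i\in\Z[x_1,\dots,x_N]$. Their values at $\x_j$ lie in $D_j\Z_S$. Proposition \ref{slope} therefore gives $\gamma\dim W_d\le w(W_d)$. Together with \eqref{hilbert} and \eqref{loss}, this yields $\gamma\ll1/d$, with an implied constant independent of $d$. Letting $d\to\infty$ gives $\gamma=0$.
\end{proof}

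\begin{thebibliography}{99}
\bibitem{AB} B.~Adamczewski and Y.~Bugeaud, \emph{Palindromic continued fractions}, Ann. Inst. Fourier \textbf{57} (2007), 1557--1574.
\bibitem{Barthe} F.~Barthe, \emph{On a reverse form of the Brascamp--Lieb inequality}, Invent. Math. \textbf{134} (1998), 335--361.
\bibitem{BG} E.~Bombieri and W.~Gubler, \emph{Heights in Diophantine Geometry}, Cambridge University Press, 2006.
\bibitem{BCZ} Y.~Bugeaud, P.~Corvaja and U.~Zannier, \emph{An upper bound for the G.C.D. of $a^n-1$ and $b^n-1$}, Math. Z. \textbf{243} (2003), 79--84.
\bibitem{BdM} Y.~Bugeaud and B.~de Mathan, \emph{Refinements of Peck's theorem on simultaneous approximation to algebraic numbers}, arXiv:2609.29360.
\bibitem{BN} Y.~Bugeaud and K.~D.~Nguyen, \emph{Some arithmetical properties of convergents to algebraic numbers}, arXiv:2209.07485.
\bibitem{AS} \emph{A classical proof of Vojta's conjecture for blowups of abelian surfaces and Silverman's GCD conjecture for elliptic divisibility sequences}, preprint, arXiv:2612.27652.
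\bibitem{CZ} P.~Corvaja and U.~Zannier, \emph{A lower bound for the height of a rational function at $S$-unit points}, Monatsh. Math. \textbf{144} (2005), 203--224.
\bibitem{Faltings} G.~Faltings, \emph{Mumford-Stabilit\"at in der algebraischen Geometrie}, Proceedings of the International Congress of Mathematicians (Z\"urich, 1994), Birkh\"auser, 1995, 648--655.
\bibitem{FW} G.~Faltings and G.~W\"ustholz, \emph{Diophantine approximations on projective spaces}, Invent. Math. \textbf{116} (1994), 109--138.
\bibitem{Forster} J.~Forster, \emph{A linear lower bound on the unbounded error probabilistic communication complexity}, J. Comput. System Sci. \textbf{65} (2002), 612--625.
\bibitem{HL} K.~Huang and A.~Levin, \emph{Greatest common divisors on the complement of numerically parallel divisors}, arXiv:2207.14432.
\bibitem{Laurent} M.~Laurent, \emph{\'Equations diophantiennes exponentielles}, Invent. Math. \textbf{78} (1984), 299--327.
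\bibitem{Levin} A.~Levin, \emph{Greatest common divisors and Vojta's conjecture for blowups of algebraic tori}, Invent. Math. \textbf{215} (2019), 493--533.
\bibitem{Peck} L.~G.~Peck, \emph{Simultaneous rational approximations to algebraic numbers}, Bull. Amer. Math. Soc. \textbf{67} (1961), 197--201.
\bibitem{Ridout} D.~Ridout, \emph{Rational approximations to algebraic numbers}, Mathematika \textbf{4} (1957), 125--131.
\bibitem{Schmidt} W.~M.~Schmidt, \emph{Diophantine Approximation}, Lecture Notes in Math. \textbf{785}, Springer, 1980.
\bibitem{Silverman} J.~H.~Silverman, \emph{Generalized greatest common divisors, divisibility sequences, and Vojta's conjecture for blowups}, Monatsh. Math. \textbf{145} (2005), 333--350.
\bibitem{Totaro} B.~Totaro, \emph{Tensor products of semistables are semistable}, in Geometry and Analysis on Complex Manifolds, World Scientific, 1994, 242--250.
\bibitem{Vojta} P.~Vojta, \emph{Diophantine Approximations and Value Distribution Theory}, Lecture Notes in Math. \textbf{1239}, Springer, 1987.
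\bibitem{WY} J.~T.-Y.~Wang and Y.~Yasufuku, \emph{Greatest common divisors of integral points of numerically equivalent divisors}, Algebra Number Theory \textbf{15} (2021), 287--305.
\bibitem{Xiao} Z.~Xiao, \emph{Greatest common divisors for polynomials in almost units and applications to linear recurrence sequences}, Math. Z. \textbf{306} (2024).
\end{thebibliography}
\end{document}
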